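\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\Map}{\mathrm{Map}}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{R})}
\newcommand{\Homeo}{\mathrm{Homeo}^+(S)}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\arc}[2]{\mathopen]#1,#2\mathclose[}

\begin{document}

\title[The Tits alternative on infinite surfaces]{Invariant laminations and the Tits alternative on infinite surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a hyperbolic Riemann surface whose covering group is infinitely generated and of the first kind, and let $H$ be any subgroup of its mapping class group. We prove that if $H$ preserves no geodesic lamination, then it is the deck group of a regular covering of a triangle orbifold, or it preserves a filling family of simple geodesics which is locally a pair of transverse laminations, or it contains a free group of rank two. This is a version of the subgroup classification of Ivanov, McCarthy and Papadopoulos for big mapping class groups, where the algebraic Tits alternative is false.

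The proof takes place on the circle at infinity and applies to all groups of orientation preserving circle homeomorphisms. We show that every such group preserves a lamination, or is conjugate into $\PSL$, or contains a non-trivial element with at least four fixed points.
\end{abstract}

\section{Introduction}

In this paper $X=\tilde X/\Gamma$ is a hyperbolic Riemann surface whose covering group $\Gamma$ is of the first kind and is not finitely generated. We refer to it as an {\it infinite} surface. Every orientable surface of infinite topological type carries such a structure (see \cite{BS}). The mapping class group $\Map(X)$ consists of the isotopy classes of orientation preserving homeomorphisms of $X$. \v Sari\'c \cite{Sa} proved that the lifts of these homeomorphisms act on the space of geodesics of $\tilde X$. Hence $\Map(X)$ acts on the geodesic laminations of $X$. We use this action to classify the subgroups of $\Map(X)$.

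For a closed surface the classification is due to McCarthy and Papadopoulos \cite{MP} and Ivanov \cite{Iv}. A subgroup is finite, or is reducible, or preserves the pair of laminations of a pseudo-Anosov class, or contains two independent pseudo-Anosov classes. It is closely tied to the Tits alternative, which says that a subgroup is virtually abelian or contains a non-abelian free group (see \cite{Mc}, \cite{Iv}).

For infinite surfaces there is no algebraic statement of this kind. Every countable group is the isometry group of a hyperbolic surface of infinite type (see \cite{APV}), and the Tits alternative fails by the work of Lanier and Loving \cite{LL} and Allcock \cite{Al}. There are positive results for special subgroups. Afton, Calegari, Chen and Lyman \cite{ACCL} realized the finite subgroups by isometries. Hurtado and Militon \cite{HM} proved a weak Tits alternative for smooth mapping classes relative to the ternary Cantor set. Invariant laminations have been constructed for several families of individual mapping classes (for example, see \cite{CCF}, \cite{BFT}, \cite{AP}). We show that the geometric form of the classification holds for every subgroup.

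Two notions enter the statement. A {\it net} is a non-empty closed set of geodesics of $\tilde X$ in which no three geodesics cross pairwise. Every lamination is a net, and near each crossing point a net is a pair of transverse laminations. A net {\it fills} if every geodesic crosses one of its members. A {\it saddle} is a homeomorphism of the circle at infinity which maps some box of geodesics into its interior, and a {\it saddle class} is a mapping class with a lift that is a saddle. The model is a lift of a pseudo-Anosov map that fixes a regular point. We prove (see Section 7)

\begin{theorem}\label{thm:main}
Let $X$ be an infinite surface and let $H$ be a subgroup of $\Map(X)$ which preserves no geodesic lamination. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] For some hyperbolic structure on $X$, the group $H$ is the deck group of a regular covering of a sphere with three cone points.
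\item[(ii)] $H$ contains saddle classes and preserves a filling net whose members project to simple geodesics of $X$.
\item[(iii)] $H$ preserves no net, and it contains a free group of rank two whose non-trivial elements are all saddle classes.
\end{enumerate}
\end{theorem}

The group $H$ need not be countable, discrete or quasiconformal, and nothing is assumed about the geometry of $X$. The theorem gives a Tits alternative.

\begin{corollary}\label{cor:tits}
A subgroup of $\Map(X)$ which contains no non-abelian free group either preserves a net or is a deck group as in {\rm (i)}. If $X$ has at least three ends, then it preserves a net.
\end{corollary}

For example, this applies to any group without non-abelian free subgroups that acts on the sphere by orientation preserving homeomorphisms and leaves a Cantor set invariant. Cases (i) and (ii) both occur for polycyclic groups (see Examples \ref{ex:tri} and \ref{ex:net}). For smaller groups the net splits into two laminations.

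\begin{theorem}\label{thm:semi}
Let $H$ be a subgroup of $\Map(X)$ which contains no free semigroup of rank two. Then either $H$ is a deck group as in {\rm (i)}, or a subgroup of index at most two in $H$ preserves a geodesic lamination. If $H$ is a torsion group, the index can be taken to be one.
\end{theorem}

This covers all virtually nilpotent groups and all groups of subexponential growth. We do not know whether the net in (ii) always splits, and we do not describe further the subgroups that preserve a lamination.

These results follow from a theorem about the circle $S$. A subgroup of $\Homeo$ is called {\it proximal} if it can map any closed arc into any open arc. We prove (see Section 6)

\begin{theorem}\label{thm:circle}
Let $G$ be a proximal subgroup of $\Homeo$ which preserves no lamination and is not conjugate into $\PSL$. Then there is a non-empty closed $G$-invariant set $M$ of geodesics with the following properties.
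\begin{enumerate}
\item[(a)] $M$ is contained in the closure of the orbit of every geodesic.
\item[(b)] For any $s,u\in M$, some sequence in $G$ collapses the two open arcs bounded by $s$ to the two endpoints of $u$.
\item[(c)] $G$ contains a saddle. If $M$ is not a net, then $G$ contains a free group of rank two whose non-trivial elements are all saddles.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:all}
Every subgroup $G$ of $\Homeo$ preserves a lamination, or is conjugate into $\PSL$, or contains a saddle. In particular, if the non-trivial elements of $G$ have at most three fixed points, then $G$ preserves a lamination or is conjugate into $\PSL$.
\end{theorem}

Kova\v cevi\'c \cite{Ko} constructed groups whose elements are individually conjugate to M\"obius maps, but which are not conjugate into $\PSL$ (see also \cite{BCT}). By Theorem \ref{thm:all}, every such group preserves a lamination.

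The proof has three steps. In Section 3 we show that, without an invariant lamination, any geodesic can be moved across any other in a prescribed direction. In Section 5 we use this to simplify a degenerate pointwise limit of elements of $G$, first to a map with finite image and then to a map with two plateaus. In Section 6 these limits are used to play ping-pong with boxes of geodesics.

Several tools are borrowed. The convergence group theorem is used as a black box. Building laminations from convex hulls of connected families of geodesics is a standard device (for example, see Calegari \cite{Ca}). The exchange of crossing geodesics in Proposition \ref{prop:cross} is modeled on Aubry--Mather theory (see \cite{Ba}). The semigroup of pointwise limits is that of Ellis \cite{El}. The plan of obtaining free groups from contracting sequences follows Margulis \cite{Ma}.

\section{Mapping classes and the circle at infinity}

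Let $S$ be an oriented circle, regarded as the ideal boundary of the hyperbolic plane. For distinct $a,b\in S$ we denote by $\arc ab$ the open arc that runs from $a$ to $b$ in the positive direction, and by $[a,b]$ its closure. Unless we say otherwise, an arc has two distinct endpoints. A {\it gap} of a closed set $Z\subset S$ is a component of $S\setminus Z$.

We identify a geodesic with the unordered pair of its endpoints, and an oriented geodesic with an ordered pair $(q,p)$. The {\it chord} of an arc is the geodesic with the same endpoints. Two geodesics {\it cross} if their four endpoints are distinct and alternate on $S$. This is an open condition. The {\it crossing graph} of a set of geodesics has these geodesics as vertices, and its edges join the pairs that cross.

A {\it lamination} is a non-empty closed set of geodesics no two of which cross. If a subgroup of $\Homeo$ preserves a non-empty set of geodesics without crossings, then the closure of this set is an invariant lamination.

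For disjoint closed arcs $I$ and $J$, the {\it box} $Q=I\times J$ is the set of geodesics joining $I$ to $J$. Its interior is denoted by $Q^\circ$. An element $g\in\Homeo$ is a {\it saddle} if $gQ\subset Q^\circ$ for some box $Q$. In this case $g^2$ maps each of $I$ and $J$ into its own interior, and $g^{-2}$ does the same for the closures of the two complementary arcs. Thus $g^2$ is non-trivial and has at least four fixed points. Positive powers and conjugates of saddles are saddles, and no M\"obius map is a saddle.

A group $G\le\Homeo$ is a {\it convergence group} if every sequence in $G$ has a subsequence that converges either uniformly to a homeomorphism, or locally uniformly off one point to a constant. We will use the following theorem of Tukia \cite{Tu}, Gabai \cite{Ga} and Casson--Jungreis \cite{CJ}, which is due to Hinkkanen \cite{Hi} in the non-discrete case.

\begin{theorem}\label{thm:conv}
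A convergence subgroup of $\Homeo$ is conjugate to a subgroup of $\PSL$.
\end{theorem}

Now let $X=\tilde X/\Gamma$ be an infinite surface and let $S=\partial_\infty\tilde X$. Every lift of a homeomorphism of $X$ induces a homeomorphism of $S$ which normalizes $\Gamma$ (see \cite[Theorem 3.6]{Sa} and its proof). For $H\le\Map(X)$, let $G_H\le\Homeo$ be the group of maps induced by all lifts of all elements of $H$. Homotopic homeomorphisms of $X$ are isotopic (see \cite{Ep}), so there is an exact sequence
\begin{equation}\label{eq:exact}
1\to\Gamma\to G_H\to H\to 1 .
\end{equation}
The geodesic laminations of $X$ correspond to the $\Gamma$-invariant laminations of $S$. We say that $H$ {\it preserves} a lamination or a net if $G_H$ does. Since $\Gamma$ is of the first kind, the pairs of fixed points of its hyperbolic elements are dense in $S\times S$. Therefore $\Gamma$, and hence $G_H$, is proximal.

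\section{Groups without invariant laminations}

Throughout this section $G$ is a subgroup of $\Homeo$ that preserves no lamination.

\begin{lemma}\label{lem:fill}
Let $y$ be a geodesic. The crossing graph of the orbit $Gy$ is connected, and every geodesic crosses a member of $Gy$.
\end{lemma}

\begin{proof}
Let $C$ be a component of the crossing graph and let $Z(C)$ be the closure of the set of endpoints of its members. We call the chords of the gaps of $Z(C)$ the {\it sides} of $C$.

Suppose that a geodesic $z$ crosses no member of $C$. We claim that $Z(C)$ lies in one of the two closed arcs bounded by $z$. If $z\in C$, then $C=\{z\}$ and this is clear. Otherwise each member of $C$ has both endpoints in exactly one of the two closed arcs, and members that cross select the same arc. This proves the claim. In particular, $z$ crosses no side of $C$.

A side of $C$ crosses no member of $C$ by definition, and it crosses no member of another component by the claim. Using the claim once more, we see that no two sides cross, whichever components they belong to. The set of all sides is $G$-invariant, so it is empty. Thus $Z(C)=S$, and by the claim every geodesic crosses a member of $C$. This applies to the members of $Gy$, so $C=Gy$.
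\end{proof}

We next show that the direction of a crossing can be prescribed.

\begin{proposition}\label{prop:cross}
For every open arc $I$ and every oriented geodesic $(q,p)$ there exists $g\in G$ such that $gq\in I$ and $gp\notin\bar I$.
\end{proposition}

\begin{proof}
Let $T$ be the set of oriented geodesics $(q,p)$ for which the conclusion fails. Thus $(q,p)\in T$ if every $G$-translate of $I$ that contains $q$ contains $p$ in its closure. The set $T$ is closed and $G$-invariant. We assume that it is non-empty and construct an invariant lamination.

We first note that
\begin{equation}\label{eq:exchange}
\text{if $(q,p),(q',p')\in T$ cross, then $(q,p'),(q',p)\in T$.}
\end{equation}
Indeed, let $I'$ be a translate of $I$ containing $q$. Its closure contains $p$, so $I'$ contains one of the two open arcs between $q$ and $p$. Hence $I'$ contains $p'$ or $q'$, and in both cases $p'\in\bar{I'}$. This gives $(q,p')\in T$, and the other statement is symmetric.

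We say that $(q',p')$ {\it overtakes} $(q,p)$ if $p'\in\arc pq$ and $q'\in\arc qp$. If two oriented geodesics cross, then one of them overtakes the other. Let $N$ be the set of members of $T$ that are not overtaken by any member of $T$. Then $N$ is $G$-invariant and has no crossings. It remains to prove that $N\neq\emptyset$.

Write $I=\arc ab$. By Lemma \ref{lem:fill} some $(q_0,p_0)\in T$ crosses the chord of $I$. By the definition of $T$ we have $p_0\in\arc ab$ and $q_0\in\arc ba$. The arcs $[p_0,b]$ and $[q_0,a]$ are disjoint, so
$$
\{(q,p)\in T:\ q\in[q_0,a],\ p\in[p_0,b]\}
$$
is compact and non-empty. Choose a member $(q,p)$ of this set which maximizes the distance from $q_0$ to $q$ plus the distance from $p_0$ to $p$, measured along these two arcs.

Suppose that $(q',p')\in T$ overtakes $(q,p)$. By \eqref{eq:exchange} both $(q,p')$ and $(q',p)$ belong to $T$. Maximality forces $p'\in\arc bq$ and $q'\in\arc ap$. Then $q'\in I$ and $p'\notin\bar I$, which contradicts $(q',p')\in T$. Hence $(q,p)\in N$.
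\end{proof}

\begin{lemma}\label{lem:cocompact}
If $G$ is also proximal, then there is a compact set $K$ of oriented geodesics which meets every $G$-orbit of oriented geodesics.
\end{lemma}

\begin{proof}
Choose $k\in G$ which maps a closed arc into its interior. Then $k$ is non-trivial, and it has one fixed point inside this arc and one outside. Let $I$ be a gap of the fixed point set of $k$, and let $J\subset I$ be a closed arc which meets every $\langle k\rangle$-orbit in $I$. By Proposition \ref{prop:cross}, we can move any oriented geodesic so that $q\in I$ and $p\notin I$. A power of $k$ then moves it into $K=J\times(S\setminus I)$.
\end{proof}

\section{Limit maps}

Let $G$ be a subgroup of $\Homeo$. We denote by $\E$ the closure of $G$ in the space of all maps $S\to S$ with the topology of pointwise convergence, and we call its elements {\it limit maps}. A {\it plateau} of $e\in\E$ is an open arc which is the interior of a fiber of $e$. By our convention on arcs, a map that is constant off one point has no plateau.

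\begin{lemma}\label{lem:ellis}
The space $\E$ is compact and closed under composition. Every limit map is the pointwise limit of a sequence in $G$, and every sequence in $G$ has a pointwise convergent subsequence. A limit map has connected fibers and at most countably many discontinuities.

If $g_n\to e$ and $I$ is a plateau of $e$, then the convergence is uniform on compact subsets of $I$, and $e(x)\neq e(I)$ for all $x\notin\bar I$.
\end{lemma}

\begin{proof}
Identify $S$ with $\mathbb R/\mathbb Z$ and lift each $g\in G$ to a map $\tilde g$ of $\mathbb R$ with $\tilde g(0)\in[0,1]$. The pointwise closure of these lifts is compact, so it projects onto $\E$. It consists of non-decreasing functions $F$ with $F(x+1)=F(x)+1$. This gives the statements on fibers and discontinuities. A sequence of non-decreasing functions converges to $F$ everywhere once it does so on a countable dense set that contains the discontinuities of $F$. Together with Helly's selection theorem, this gives the statements on sequences. If $g_n\to e$ and $e'\in\E$, then $g_ne'\in\E$ and $g_ne'\to ee'$, so $ee'\in\E$.

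The fiber with interior $I$ is connected, so it lies in $\bar I$. Let $[x,x']\subset I$ and $z\notin\bar I$. The endpoints of the arc $g_n[x,x']$ tend to $e(I)$, and this arc misses $g_n(z)$, which tends to a different point. Hence the arc shrinks to $e(I)$.
\end{proof}

\begin{lemma}\label{lem:plateau}
If no limit map has a plateau, then $G$ is a convergence group.
\end{lemma}

\begin{proof}
Given a sequence $g_n$ in $G$, pass to a subsequence such that the lifts $\tilde g_n$ and $\tilde g_n^{-1}$ converge pointwise to $F$ and $F^*$. Suppose that one of these functions is constant on an open interval. Since there are no plateaus, it is constant on an open interval of length one. Then $g_n$ or $g_n^{-1}$ converges to a constant locally uniformly off one point, and therefore both do.

Otherwise $F$ is strictly increasing. It has no jumps, because $F^*$ is constant on an open interval over which $F$ jumps. So $F$ is a homeomorphism, and the convergence is uniform by monotonicity.
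\end{proof}

The following lemma will be used to move polygons into general position.

\begin{lemma}\label{lem:discrete}
Suppose that $G$ preserves no lamination, and that the orbit $Gm$ of some geodesic $m$ meets every compact set of geodesics in a finite set. Then no limit map has a plateau.
\end{lemma}

\begin{proof}
Let $y\in Gm$ and let $J$ be one of the two open arcs bounded by $y$. Denote by $L(y,J)$ the set of endpoints in $J$ of the members of $Gm$ that cross $y$. By Lemma \ref{lem:fill} this set is non-empty. By our assumption, only finitely many of these members end in a given compact subset of $J$. Thus $L(y,J)$ is closed and discrete in $J$, and it is ordered like an interval of $\mathbb Z$.

Let $G_y$ be the subgroup of $G$ that fixes both endpoints of $y$. We claim that $G_y$ acts freely on $L(y,J)$. Suppose that $k\in G_y$ fixes a point of $L(y,J)$. Then $k$ permutes, preserving their order, the finitely many members that cross $y$ and end at this point. So $k$ fixes both endpoints of a member that crosses $y$.

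Now, whenever $k$ fixes the endpoints of two crossing members $y_1$ and $y_2$, it fixes a point of each of the two sets $L(y_1,\cdot)$. It then fixes both sets pointwise, and so it fixes the endpoints of every member that crosses $y_1$. By Lemma \ref{lem:fill} the crossing graph of $Gm$ is connected and the endpoints of its members are dense. Hence $k$ is the identity, which proves the claim.

It follows that $G_y$ is either trivial or infinite cyclic. In the second case its generator $k$ shifts two bi-infinite sequences, one on each side of $y$, so it has no fixed points other than the endpoints of $y$. It moves both sides toward the same endpoint. Otherwise the iterates of a member crossing $y$ would converge to $y$, contrary to our assumption. Therefore every pointwise limit of elements of $G_y$ is a homeomorphism or is constant off one point.

Finally, suppose that $g_n\to e$ and that $I$ is a plateau of $e$. Choose $y\in Gm$ which crosses the chord of $I$. The map $e$ takes different values at the endpoints of $y$, so $g_ny$ converges to a geodesic. By our assumption, $g_ny$ is eventually constant as an oriented geodesic. Thus the $g_n$ eventually lie in one coset $gG_y$, and $e$ has no plateau. This is a contradiction.
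\end{proof}

\section{Limit maps with finite image}

Throughout this section $G$ is proximal, preserves no lamination, and is not a convergence group. By Lemma \ref{lem:plateau} we can fix a limit map $e_0$ with a plateau $I_0$. We also fix a compact set $K$ as in Lemma \ref{lem:cocompact}.

\begin{proposition}\label{prop:finite}
There is a limit map with finite image and at least two plateaus.
\end{proposition}

\begin{proof}
We divide the proof into three steps.

\vskip .2cm
\noindent{\it Step 1: two plateaus.} Let $x\notin\bar I_0$ be a point where $e_0$ is continuous. Then $e_0(x)\neq e_0(I_0)$. By Proposition \ref{prop:cross} there is $g\in G$ with $ge_0(x)\in I_0$ and $ge_0(I_0)\notin\bar I_0$. The limit map $e_0ge_0$ is constant on $I_0$, and it is constant with a different value on an open arc $I_1$ around $x$.

\vskip .2cm
\noindent{\it Step 2: a maximal collapse.} Let $\Sigma$ be the set of all $e\in\E$ that are constant on $I_0$ and on $I_1$ and satisfy $(e(I_0),e(I_1))\in K$. It is compact, and it is non-empty by Step 1 and the choice of $K$. The {\it kernel} of $e$ is the equivalence relation $e(x)=e(x')$ on $S$. The maps in $\Sigma$ whose kernels contain a given relation form a closed set. By compactness and Zorn's lemma, some $e\in\Sigma$ has a maximal kernel.

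Put $V=e(S)$, $q=e(I_0)$ and $p=e(I_1)$, and let $u$ be the geodesic with endpoints $q$ and $p$. Then
\begin{equation}\label{eq:rigid}
\text{every $e'\in\E$ with $e'(q)\neq e'(p)$ is injective on $V$.}
\end{equation}
Indeed, $ge'e\in\Sigma$ for some $g\in G$. The kernel of this map contains the kernel of $e$, so the two are equal.

The set $V$ is not dense. To see this, use Proposition \ref{prop:cross} to find $g\in G$ with $gq\in I_0$ and $gp\notin\bar I_0$. By \eqref{eq:rigid} the map $e_0g$ is injective on $V$, so the arc $g^{-1}I_0$ contains at most one point of $V$.

\vskip .2cm
\noindent{\it Step 3: $V$ is finite.} Choose a sequence $g_n\to e$ such that $g_n^{-1}$ converges to a limit map $e^*$. We need two properties of $e^*$.

First, $e^*$ is constant on each gap of $\bar V$. Suppose that it is not constant on a closed arc $J$ disjoint from $\bar V$. Then some point $z$ lies in $g_n^{-1}J$ for all large $n$. This gives $e(z)\in J$, which is impossible.

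Second, $e^*(x)\neq e^*(x')$ whenever $x\in\arc qp$ and $x'\in\arc pq$. Choose closed arcs $J_0\subset I_0$ and $J_1\subset I_1$. The arcs $g_nJ_0$ and $g_nJ_1$ shrink to $q$ and $p$. Hence, for large $n$, the points $g_n^{-1}x$ and $g_n^{-1}x'$ lie in different gaps of $J_0\cup J_1$. These two gaps have disjoint closures.

Now let $g\in G$ be such that $gu$ crosses $u$. By the second property and \eqref{eq:rigid}, the map $e^*g$ is injective on $V$. By the first property, each gap of $\bar V$ contains at most one point of $gV$. Denote by $V'$ the set of accumulation points of $V$. A point outside $V'$ has a punctured neighborhood covered by at most two gaps of $\bar V$, so it is not an accumulation point of $gV$. Thus $gV'\subset V'$. The geodesic $g^{-1}u$ also crosses $u$, so $gV'=V'$.

By Lemma \ref{lem:fill}, the elements $g$ for which $gu$ crosses $u$ generate $G$. Hence $V'$ is a closed $G$-invariant set, and $V'\neq S$ because $V$ is not dense. Since $G$ is proximal, $V'$ is empty and $V$ is finite. The arcs $I_0$ and $I_1$ lie in different plateaus of $e$.
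\end{proof}

Let $r\geq 2$ be the least number of plateaus of a limit map as in Proposition \ref{prop:finite}. We call a limit map with finite image and exactly $r$ plateaus a {\it staircase}. Its plateaus are the gaps of a set $B$ of $r$ points, and its values on the plateaus form another set $A$ of $r$ points. We call $B$ the {\it jump set} and $A$ the {\it value set}.

Suppose that $g_n$ converges to such a staircase. Let $J$ be the gap of $A$ between the values on two consecutive plateaus. The uniform convergence in Lemma \ref{lem:ellis} shows that $g_n^{-1}$ converges on $J$ to the common endpoint of these plateaus on the corresponding side. Hence
\begin{equation}\label{eq:inverse}
\text{every limit of $g_n^{-1}$ is a staircase with jump set $A$ and value set $B$.}
\end{equation}
Thus the jump sets and the value sets form the same $G$-invariant family. We call its members {\it polygons}.

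\begin{lemma}\label{lem:poly}
Let $A$ be a polygon and $e'\in\E$. Then either $e'$ is constant on $A$, or it is injective on $A$ and $e'(A)$ is a polygon.
\end{lemma}

\begin{proof}
Let $e$ be a staircase with value set $A$. If $e'(A)$ has $j\geq2$ points, then $e'e$ has finite image and exactly $j$ plateaus, with values $e'(A)$. Since $j\le r$, the minimality of $r$ gives $j=r$.
\end{proof}

Our goal is to prove that $r=2$. In the next two lemmas we assume that $r\geq3$. We say that two polygons are {\it linked} if the interiors of their convex hulls meet. Equivalently, one of them is not contained in the closure of a gap of the other. They are {\it disjoint} if they are disjoint as subsets of $S$.

\begin{lemma}\label{lem:linked}
Let $B$, $C$ and $D$ be polygons.
\begin{enumerate}
\item If $B$ and $C$ are linked, then each gap of $B$ contains at most one point of $C$.
\item If $C$ and $D$ are linked and disjoint, and $B$ is linked with $C$, then $B$ is linked with $D$.
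\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $e$ be a staircase with jump set $B$, and let $I$ be a gap of $B$ that meets $C$. Since $C\not\subset\bar I$, the map $e$ is not constant on $C$. By Lemma \ref{lem:poly} it is injective on $C$, so $I$ contains only one point of $C$.

(2) By (1) and disjointness, each of the $r$ gaps of $D$ contains exactly one point of $C$. Suppose that $D\subset\bar J$ for a gap $J$ of $B$. Then $J$ contains $r-1\geq2$ gaps of $D$, and hence two points of $C$. This contradicts (1).
\end{proof}

\begin{lemma}\label{lem:general}
If the polygons $C$ and $D$ are linked, then there is a polygon $E$ which is linked with both and disjoint from both.
\end{lemma}

\begin{proof}
Label the points of some polygon, so that it becomes a point of $S^r$. Let $\mathcal A$ be the closure of its $G$-orbit in $S^r$, with the constant tuples removed. By Lemma \ref{lem:poly}, each $(v_1,\dots,v_r)\in\mathcal A$ has distinct coordinates, and these form a polygon. Hence, for $i\neq j$, the projection $(v_i,v_j)$ is a proper map from $\mathcal A$ to the space of oriented geodesics.

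Every non-empty closed invariant subset of $\mathcal A$ meets the compact set where $(v_1,v_2)\in K$. By Zorn's lemma there is a minimal such subset $\V$. If a coordinate $v_i$ is constant on a non-empty open subset of $\V$, then by minimality it is locally constant on all of $\V$.

Suppose that two coordinates $v_i$ and $v_j$ are locally constant on $\V$. By properness, the invariant set of geodesics $\{v_i,v_j\}$ meets every compact set in a finite set. This contradicts Lemma \ref{lem:discrete}, since $e_0$ has a plateau. After relabeling, we can therefore assume that all level sets of $v_2,\dots,v_r$ are nowhere dense in $\V$.

Let $J$ be a gap of $C\cup D$. By Proposition \ref{prop:cross}, the open subset of $\V$ defined by $v_1\in J$ and $v_2\notin\bar J$ is non-empty. So it contains a tuple with $v_2,\dots,v_r\notin C\cup D$. The corresponding polygon $E$ is disjoint from $C\cup D$.

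The geodesic $\{v_1,v_2\}$ separates the two endpoints of $J$, so $C\cup D$ has points on both of its sides. It does not separate $C$ from $D$, since these polygons are linked. Hence it separates two points of $C$ or two points of $D$, and $E$ is linked with one of them. By Lemma \ref{lem:linked}(2), it is linked with the other as well.
\end{proof}

\begin{proposition}\label{prop:two}
We have $r=2$.
\end{proposition}

\begin{proof}
Assume that $r\geq3$. We claim that linking is transitive. Let $B$ be linked with $C$ and let $C$ be linked with $D$. Take $E$ as in Lemma \ref{lem:general}. Applying Lemma \ref{lem:linked}(2) twice, we find that $B$ is linked with $E$, and then with $D$.

Fix a polygon $A$ and a geodesic $u$ joining two of its points. If $gu$ crosses $g'u$, then $gA$ and $g'A$ are linked. By Lemma \ref{lem:fill} and transitivity, every translate of $A$ is linked with $A$. But $G$ is proximal, so some translate of $A$ lies in a gap of $A$. This is a contradiction.
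\end{proof}

\section{The minimal set and free subgroups}

For geodesics $s$ and $u$, we write $s\to u$ if some sequence $g_n$ in $G$ converges to one endpoint of $u$ on one open arc bounded by $s$, and to the other endpoint on the other arc. By Lemma \ref{lem:ellis} the convergence is locally uniform on these arcs. Hence $g_ny\to u$ uniformly as $y$ ranges over a compact set of geodesics that cross $s$.

The relation is unchanged when $s$ and $u$ are moved by any two elements of $G$. It is symmetric: as in \eqref{eq:inverse}, the sequence $g_n^{-1}$ shows that $u\to s$. For fixed $s$, the set of $u$ with $s\to u$ is closed by a diagonal argument.

\begin{proof}[Proof of Theorem \ref{thm:circle}]
By Theorem \ref{thm:conv}, $G$ is not a convergence group. By Proposition \ref{prop:two} there are geodesics with $s_0\to u_0$. Let $M$ be the closure of $Gu_0$.

(a) By Lemma \ref{lem:fill}, every orbit contains a geodesic that crosses $s_0$. Therefore its closure contains $u_0$, and hence $M$. In particular, every orbit in $M$ is dense in $M$.

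(b) Since $u_0\to s_0$, the same argument shows that $s_0$ lies in every orbit closure. So $s_0\in M$. Let $s,u\in M$. Since $Gu_0$ is dense in $M$, we have $s_0\to s$, and therefore $s\to s_0$. Since $Gs_0$ is dense in $M$, we get $s\to u$.

(c) The set $M$ is not a lamination, so it has two members $s$ and $u$ that cross. Choose a box $Q$ with $u\in Q^\circ$ such that all geodesics of $Q$ cross $s$. If $g_n$ is a sequence for $s\to u$, then $g_nQ\subset Q^\circ$ for large $n$. Thus $G$ contains a saddle.

Suppose that $M$ is not a net, and let $s,u,y\in M$ cross pairwise. For the same sequence, both $g_nu$ and $g_ny$ converge to $u$. For large $n$ they cross $s$ and $y$, and they always cross each other. So $s$, $y$, $g_nu$ and $g_ny$ are four members of $M$ that cross pairwise.

We index these four geodesics as $u_x$, where $x$ runs over the letters $a,a^{-1},b,b^{-1}$. Choose boxes $Q_x$ with $u_x\in Q_x^\circ$, so small that every geodesic of $Q_x$ crosses $u_{x'}$ for all $x'\neq x$. Let $a\in G$ be a late term of a sequence for $u_{a^{-1}}\to u_a$, and let $b\in G$ be a late term of a sequence for $u_{b^{-1}}\to u_b$. The inverse sequences realize the reverse relations. Hence, for all letters $x$ and $x'$,
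$$
xQ_{x'}\subset Q_x^\circ\qquad\text{whenever } x'\neq x^{-1}.
$$
If $w=x_1\cdots x_k$ is a non-empty cyclically reduced word, it follows that $wQ_{x_1}\subset Q_{x_1}^\circ$. So $w$ is a saddle. Every non-empty reduced word is conjugate to a cyclically reduced one. Therefore $a$ and $b$ generate a free group whose non-trivial elements are saddles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Assume that $G$ preserves no lamination and is not conjugate into $\PSL$. The action on $S$ is then minimal. Indeed, the geodesics ending at a global fixed point would form an invariant lamination. If a proper closed invariant set had more than one point, the chords of its gaps would give one.

We use the structure of minimal actions (see Ghys \cite[Section 5.2]{Gh} and Margulis \cite{Ma}). A minimal group which is not conjugate to a group of rotations commutes with a homeomorphism $\theta\in\Homeo$ of finite order $k\geq1$, such that the induced action on the circle $S/\langle\theta\rangle$ is proximal.

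If $k=1$, then $G$ contains a saddle by Theorem \ref{thm:circle}. If $k\geq2$, choose $g\in G$ which maps a closed arc of $S/\langle\theta\rangle$ into its interior. Then $g^k$ maps each of the $k$ lifts of this arc into its own interior, so $g^k$ is a saddle. The last statement of the theorem holds because the square of a saddle is non-trivial and has at least four fixed points.
\end{proof}

\section{Subgroups of the mapping class group}

We return to an infinite surface $X=\tilde X/\Gamma$ and a subgroup $H\le\Map(X)$. We write $G=G_H$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $G$ is proximal and preserves no lamination.

\vskip .2cm
\noindent{\it Case 1.} Suppose that $\Delta=\psi G\psi^{-1}$ lies in $\PSL$ for some $\psi\in\Homeo$. The subgroup $\Gamma'=\psi\Gamma\psi^{-1}$ acts properly discontinuously on triples and minimally on $S$. So it is a torsion-free Fuchsian group of the first kind. The Douady--Earle extension \cite{DE} of $\psi$ descends to a homeomorphism from $X$ to $X'=\mathbb H^2/\Gamma'$. The group $\Delta$ is discrete, because it normalizes $\Gamma'$. By \eqref{eq:exact}, this homeomorphism identifies $H$ with the deck group of the regular covering of $O=\mathbb H^2/\Delta$ by $X'$.

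Suppose that a simple closed curve of the orbifold $O$ does not bound a disk containing at most one cone point or puncture. It is then represented by a hyperbolic element whose axis crosses none of its translates, which gives an invariant lamination. So there is no such curve, and $O$ is a sphere with three cone points or punctures. If there were a puncture, then $\Delta$ would preserve a tessellation by ideal polygons, whose sides form a lamination. Thus (i) holds.

\vskip .2cm
\noindent{\it Case 2.} Suppose that $G$ is not conjugate into $\PSL$, and let $M$ be given by Theorem \ref{thm:circle}. Then $H$ contains saddle classes, and $M$ fills by Lemma \ref{lem:fill}.

Let $c$ be a lift of a simple closed geodesic of $X$. Every member of $Gc$ is again such a lift, so it crosses none of its $\Gamma$-translates. This property passes to limits, and $M$ lies in the closure of $Gc$. Hence the members of $M$ project to simple geodesics. If $M$ is a net, then (ii) holds.

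If $M$ is not a net, then $H$ preserves no net, because every non-empty closed invariant set of geodesics contains $M$. The free group of Theorem \ref{thm:circle}(c) meets $\Gamma$ trivially, since $\Gamma$ contains no saddle. So it embeds in $H$, and (iii) holds.

\vskip .2cm
Finally, a group of isometries contains no saddle class. So the three cases are mutually exclusive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tits}]
A lamination is a net, so the first statement follows from Theorem \ref{thm:main}. In case (i) the group $H$ acts properly and cocompactly on $X$. It is therefore finitely generated and has the same number of ends as $X$. If this number is at least three, then $H$ contains a non-abelian free group by Stallings' theorem \cite{St}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semi}]
Assume that $H$ preserves no lamination and is not as in (i). Then we are in Case 2 above. A saddle class has infinite order, because no power of a saddle lies in $\Gamma$. This proves the statement on torsion groups. For the general statement, we split $M$ into two laminations.

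Fix crossing geodesics $s,u\in M$ and a box $Q$ with $u\in Q^\circ$, all of whose geodesics cross $s$. By Theorem \ref{thm:circle}(b),
\begin{equation}\label{eq:contract}
\text{every open set of geodesics that meets $M$ contains a translate of $Q$.}
\end{equation}
Let $P=\{g\in G: gQ\subset Q^\circ\}$, and let $\bar P$ be the image of this semigroup in $H$. It does not contain the identity, since $\Gamma$ contains no saddle.

For $\alpha,\beta\in\bar P$ we have $\alpha\bar P\cap\beta\bar P\neq\emptyset$, since otherwise $\alpha$ and $\beta$ would generate a free semigroup. It follows that $H^+=\bar P\bar P^{-1}$ is a subgroup of $H$ containing $\bar P$. Let $G^+$ be its preimage in $G$, and put
$$
\Lambda=\bigcup_{g\in G^+}g(Q^\circ\cap M).
$$
This is a $G^+$-invariant open subset of $M$.

We claim that no two members of $\Lambda$ cross. Otherwise there are $g,g'\in G^+$ and open sets $U\subset gQ^\circ$ and $U'\subset g'Q^\circ$, both meeting $M$, such that every geodesic of $U$ crosses every geodesic of $U'$. By \eqref{eq:contract} there are $k,k'\in G$ with $kQ\subset U$ and $k'Q\subset U'$. The elements $g^{-1}k$ and $g'^{-1}k'$ lie in $P$, so $k,k'\in G^+$. By the definition of $H^+$, there are $\alpha,\alpha'\in P$ and $\gamma\in\Gamma$ such that $k\alpha=\gamma k'\alpha'$. Then $k\alpha u\in U$ crosses its translate $\gamma^{-1}k\alpha u=k'\alpha'u\in U'$. This is impossible, because the members of $M$ project to simple geodesics.

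Next suppose that $g\Lambda$ meets $\Lambda$ for some $g\in G$. Then $gg_1Q^\circ\cap g_2Q^\circ$ meets $M$ for some $g_1,g_2\in G^+$. By \eqref{eq:contract} this open set contains $kQ$ for some $k\in G$. Both $(gg_1)^{-1}k$ and $g_2^{-1}k$ lie in $P$, so $g\in G^+$.

The translates of $\Lambda$ cover $M$, since every orbit is dense in $M$. By the above, they form a partition of $M$ into open sets, indexed by $G/G^+$. Each of these sets is then also closed, so it is a lamination.

Suppose that $y,y'\in M$ both cross some $z\in M$. Since $z\to u$, there is $g\in G$ with $gy,gy'\in Q^\circ$. So $y$ and $y'$ lie in the same translate of $\Lambda$. The crossing graph of $M$ is connected by Lemma \ref{lem:fill}, and we conclude that $\Lambda$ has at most two translates. Thus $H^+$ has index at most two in $H$ and preserves the lamination $\Lambda$.
\end{proof}

We end with two examples which show that neither (i) nor (ii) can be dropped from Theorem \ref{thm:main}, even for groups without free subgroups.

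\begin{example}\label{ex:tri}
Let $\Delta$ be a cocompact triangle group and let $\Gamma_0$ be a torsion-free normal subgroup of finite index. Put $\Gamma=[\Gamma_0,\Gamma_0]$. Then $X=\mathbb H^2/\Gamma$ is an infinite surface and $H=\Delta/\Gamma$ is finitely generated and virtually abelian.

An invariant lamination would descend to the closed surface $\mathbb H^2/\Gamma_0$, where it would carry a non-zero transverse measure. After averaging this measure over $\Delta/\Gamma_0$, the corresponding earthquake would deform $\Delta$. Triangle groups are rigid, so $H$ preserves no lamination.
\end{example}

\begin{example}\label{ex:net}
Let $X=\mathbb R^2\setminus\mathbb Z^2$, with the hyperbolic metric of its standard conformal structure. Let $H$ be generated by the integer translations and the linear maps
$$
A=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad R=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
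$$
Since $RAR^{-1}=A^{-1}$, the group $H$ is polycyclic.

An $H$-invariant lamination would descend to an $A$-invariant lamination of the once-punctured torus. Such a lamination contains the stable or the unstable lamination of $A$ (see \cite{CB}). These two laminations cross and are exchanged by $R$. Hence $H$ preserves no lamination. The class of $A$ is a saddle class, so $H$ is in case (ii). The invariant net is the union of the lifts of the two laminations.
\end{example}

\end{document}
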